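\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}\newcommand{\m}{\mathfrak m}\newcommand{\z}{\mathfrak z}
\newcommand{\bA}{\mathbb A}\newcommand{\bF}{\mathbb F}\newcommand{\bE}{\mathbb E}
\newcommand{\bL}{\mathbb L}\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sa}{\mathsf a}\newcommand{\sC}{\mathsf C}\newcommand{\sx}{\mathsf s}
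\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Str}{Str}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title[Periods in perturbative Chern-Simons theory]{Periods and Borel convergence of the global Chern-Simons partition function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mnev and Wernli defined the perturbative Chern-Simons partition function as a volume form on the smooth irreducible stratum of the moduli space of flat connections, and proved that its cohomology class is a topological invariant. We show that this class comes from an algebraic de Rham class on the complex character variety, which is defined over $\Q$ and has Gevrey-1 growth. The algebraic class can be nonzero when the stratum is noncompact and the original class vanishes. We then drop the assumptions of smoothness and irreducibility. For every component of the moduli space of a compact semisimple group, the partition function is a series in rational powers of $\hbar$ and in $\log\hbar$ whose Borel transform converges. Up to an overall phase and a power of $\pi$, the coefficients of the Borel transform are periods.
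\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Perturbative Chern-Simons theory attaches to an acyclic flat connection on a 3-manifold a power series whose coefficients are integrals over configuration spaces \cite{W1,AS1,AS2,Ko}. When flat connections come in families, one must also integrate over their moduli. Axelrod \cite{Ax} outlined how to do this on smooth components, and Mnev and Wernli \cite{MW1,MW2} carried it out on the smooth irreducible stratum. In this paper we determine what kind of numbers result and bound their growth. We do so on all components, including singular and reducible ones.

\subsection{The global partition function}
Throughout, $M$ is a closed connected oriented 3-manifold with a framing, and $G$ is a compact connected semisimple group. Its Lie algebra $\g$ carries a positive definite rational multiple of the Killing form. We put $h=-i\hbar$. A flat connection is \emph{irreducible} if its adjoint cohomology $H^0$ vanishes.

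On the smooth irreducible stratum $\cM'$ of the moduli space, the renormalized global partition function of \cite{MW1} has the form
\[
Z^{\mathrm{glob,ren}}=e^{iS_{CS}/\hbar}\,e^{i\varpi}\,\cY,\qquad \cY=|\tau|^{1/2}(1+O(h)).
\]
Here $\tau$ is the Ray-Singer torsion, which equals the Reidemeister torsion. The phase $\varpi(A)$ is $\frac\pi4\sign A$ plus the gravitational counterterm that makes it independent of the metric, where $\sign A$ is the eta-regularized signature of $\int\la\alpha,d_A\alpha\ra$.

The main theorem of \cite[\S5.5]{MW1} says that $[\cY]\in H^{\mathrm{top}}(\cM')[[h]]$ does not depend on the metric. Only compact components of $\cM'$ contribute to this cohomology group.

\subsection{An algebraic volume class -- main result 1}
Let $\mathbf G$ be any $\Q$-form of $G_\C$. Let $U$ be the set of irreducible representations that are smooth points of the scheme $\Hom(\pi_1M,\mathbf G)$ and have $\dim H^1=n$. The quotient $X=[U/\mathbf G^{\mathrm{ad}}]$ is an $n$-dimensional orbifold. Torsion trivializes the square of $\bL=\det TX$, and so makes $\bL$ a flat line bundle defined over $\Q$.

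\begin{thm}\label{A}
There is a class $\z=\sum_{k\ge0}\z_kh^k\in H^n(X,\bL)[[h]]$, depending only on the framed manifold $M$, with the following properties.
\begin{enumerate}
\item[(a)] $\z_0$ is the class of the tautological $\bL$-valued $n$-form. The pullback of $\z$ to $\cM'$, multiplied by $|\tau|^{1/2}$, is $[\cY]$.
\item[(b)] Every $\z_k$ lies in the algebraic de Rham cohomology $H^n_{\mathrm{dR}}(X/\Q,\bL)$.
\item[(c)] $\|\z_k\|\le\Lambda^{k+1}k!$ for some constant $\Lambda$.
\end{enumerate}
\end{thm}

Thus the partition function can be integrated over any compact $n$-cycle of the complex character variety carrying a branch of $\tau^{1/2}$. The resulting coefficients are periods in the sense of \cite{KZ}. Taken over all loop orders, they span a finite-dimensional vector space over $\Q$.

\subsection{Arbitrary components -- main result 2}

\begin{thm}\label{B}
Let $C$ be any connected component of $\Hom(\pi_1M,G)$. The Feynman rules of Section \ref{s:sing} define a series $Z_C$ in rational powers of $\hbar$ and in $\log\hbar$, with the following properties.
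\begin{enumerate}
\item[(a)] $Z_C$ depends only on the framed manifold $M$ and on $C$. If $C$ is smooth and irreducible, with generic stabilizer of order $z$ and $\dim C/G=n$, then
\[
Z_C=\frac{e^{i\varpi}}{z\,(2\pi\hbar)^{n/2}}\int_{C/G}\cY .
\]
\item[(b)] Let $u_C=e^{i\varpi(A)}$ for some $A\in C$. For every large integer $N$, the series $\hbar^NZ_C/u_C$ is the termwise Laplace transform $\int_0^\infty e^{-\xi/\hbar}B(\xi)\,d\xi$ of a series
\begin{equation}\label{nilsson}
B(\xi)=\sum_{j=0}^{j_0}\ \sum_{\mu\in\frac1q\mathbb Z_{\ge0}}B_{\mu j}\,\xi^\mu\log^j\xi
\end{equation}
which converges for small $\xi\ne0$.
\item[(c)] Every $B_{\mu j}$ belongs to $\mathcal P[1/\pi]$, where $\mathcal P$ is the ring of periods.
\end{enumerate}
\end{thm}

The constant factor $e^{iS_{CS}(C)/\hbar}$ is left out of $Z_C$.

Both proofs rest on a master equation for families of connections that need not be flat (Section \ref{s:master}). It allows a wide choice of propagators, and we use this freedom to pass to a limit in which all configuration space integrals become rational (Lemma \ref{limit}). For singular $C$ we control the zero-modes by a Gaussian factor. This turns $Z_C$ into a single Laplace integral over a neighborhood of $C$ in a power of $G$.

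\subsection{Two examples}
Let $M=\Sigma\times S^1$ with $\Sigma$ of genus at least two, and let $G=SU(2)$. Then $\cM'$ has no compact component, so $[\cY]=0$. On the other hand, $\tau^{1/2}$ is a multiple of the Liouville form of the character variety of $\Sigma$ \cite{W2}. Fix generic absolute values for the eigenvalues along a pants decomposition. The corresponding characters form a bundle of complex tori over a compact torus, with the twist flows along the fibers. This bundle retracts to a compact $n$-cycle. The twist flows are Hamiltonian for the logarithms of the eigenvalues \cite{Go}, so the Liouville form has nonzero integral over this cycle. Hence $\z\neq0$.

Next let $M$ be the double of the figure-eight knot exterior. The irreducible $SU(2)$ characters of the exterior form a circle. If $x=2\cos\vartheta\in[-1,1]$ is the trace of the meridian, the torsion form on this circle is an algebraic multiple of $d\vartheta/\sqrt{(1-x^2)(5-x^2)}$ \cite{Po,Du}. Doubling these representations and bending along the torus gives a smooth irreducible component of dimension two. By the Mayer-Vietoris formula for torsion, the leading coefficient of $Z_C/u_C$ is a nonzero algebraic multiple of
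\[
\int_0^1\frac{du}{\sqrt{u(1-u)(4-u)(5-u)}}.
\]
This number is transcendental by Schneider's theorem. So periods cannot be replaced by algebraic numbers in Theorem \ref{B}.

\subsection{Comparison to literature and historical remarks}
The formal effective action at one non-acyclic connection is treated in \cite{CM}; see \cite{Ia} for a recent variant. Witten \cite[\S5.1.2]{W3} explains heuristically how finite-dimensional integrals model degenerate critical points.

Arithmetic properties and Borel convergence of the perturbative series are predicted in \cite{Ga,DGLZ,KS}. At the trivial connection on a rational homology sphere, the configuration space invariants are known to be rational, by cohomological and general position arguments \cite{KT,Le}. Lemma \ref{limit} is a version of the general position idea which respects products of forms. Garoufalidis and L\^e \cite{GL} proved the Gevrey-1 property of the LMO invariant.

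Several tools are borrowed. The principle that a family of gauge conditions gives a closed form appears in \cite{Ax,MS,GP}. The analysis of hidden faces follows \cite{Ko,AS2}. The sheaf in \S\ref{ss:rational} imitates Sullivan's polynomial forms, the Gaussian factor is the Thom form of \cite{MQ}, and Lemma \ref{laplace}(b) uses the method of \cite{BB}.

We do not prove analytic continuation of $B(\xi)$ beyond a neighborhood of $0$, and we do not compare $Z_C$ with the Reshetikhin-Turaev invariants. Singular points are treated for compact groups only.

\section{Graph integrals}\label{s:graphs}

\subsection{Kernels and Stokes' theorem}
Let $Y$ be a manifold. Let $\bA$ be a connection with structure algebra $\g_\C$ on a bundle over $M\times Y$, with curvature $\bF$ and covariant differential $D$. We write $d_A$ for the part of $D$ along $M$, and $\cE$ for the bundle over $Y$ of adjoint-valued forms on $M$. Integration over $M$, taken to be left $\Omega(Y)$-linear, gives a pairing $\la\ ,\ \ra$ on $\Omega(Y,\cE)$. Degrees are total degrees, and commutators are graded.

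Let $M[v]$ be the compactified configuration space of $v$ points \cite{AS2}. An \emph{angular form} $\omega$ is a closed, antipodally odd 2-form of fiber integral $1$ on the sphere bundle $\partial M[2]\to M$. It is \emph{framed} if it is pulled back from $S^2$ by a framing in the given homotopy class. Unless stated otherwise, $\omega$ does not depend on $Y$.

\begin{defn}
A \emph{letter} is an operator $T$ on $\Omega(Y,\cE)$ whose kernel $\eta$ is a smooth form on $M[2]\times Y$ satisfying
\begin{equation}\label{bdry}
\eta|_{\partial M[2]\times Y}=\omega\wedge a+\eta^\Delta,
\end{equation}
where $a$ and $\eta^\Delta$ are pulled back from $M\times Y$. A \emph{word} is a product of letters, and $\cW$ is the span of the words.
\end{defn}

We call $a$ the \emph{residue}. Signs are normalized so that $[D,T]=a+T'$, where $T'$ is the letter with kernel $D\eta$. Smoothing operators are letters, and they form an ideal in $\cW$.

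Consider a graph whose vertices carry tensor-valued forms on $M\times Y$ and whose edges carry words. Subdivide the edges so that each carries one letter, and give a short loop the form $\eta^\Delta$. The \emph{graph integral} is obtained by contracting indices and integrating over $M[v]$.

\begin{lem}\label{stokes}
Suppose all vertices have valence at most three.
\begin{enumerate}
\item[(a)] The differential of a graph integral is given by the Leibniz rule, with $D$ acting on vertices and $[D,\cdot\,]$ on edges. A multiplication operator on an edge contracts that edge, and counts as zero on a short loop.
\item[(b)] If $\omega$ is a closed form on $\partial M[2]\times[0,1]$, there is one more term for each trivalent component $\Gamma'$. In this term the component is replaced by the fiber integral of $\prod_{e\in\Gamma'}\omega_e$, a 4-form on $M\times[0,1]$. It vanishes if $\omega$ is pulled back from $S^2\times[0,1]$ by a path of framings.
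\item[(c)] A graph integral depends only on the operators on its edges, and not on their expressions as sums of words.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Stokes' theorem on $M[v]$. Consider the face where a set $S$ of vertices collides. It is a bundle whose fiber is the space of configurations of $S$ in $T_xM$ modulo translations and dilations. By \eqref{bdry}, the integrand is a sum of forms from the base times products $\prod_{e\in\Gamma'}\omega_e$, where $\Gamma'$ is a graph on $S$.

Let $|S|\ge3$. If $\Gamma'$ is disconnected, or has a vertex with only one neighbor, we can move a component or that vertex without changing any edge direction. The fiber integral is then zero. If a bivalent vertex $z$ has neighbors $x\ne x'$, then $z\mapsto x+x'-z$ preserves the product and reverses orientation. The fiber integral is again zero.

For $|S|=2$, the fiber integrals of $1,\omega,\omega^2$ are $0,1,0$. The middle case gives the contracted edges.

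There remain the connected trivalent $\Gamma'$. Their fiber integrals have degree $3|S|-(3|S|-4)=4$. Such a form vanishes if it lives on $M$ or is pulled back from $[0,1]$. This proves (a) and (b).

For an edge with distinct endpoints, (c) is Fubini's theorem. Now let $T$ be a sum of words which is zero as an operator. Join two vertices by $T$ and by a letter of residue $1$, and put an arbitrary form on one vertex. Apply (a). Since $[D,T]=0$, every term vanishes by the case just treated, except the one that contracts the second edge. Hence a short loop carrying $T$ gives the zero form on $M$.
\end{proof}

The circle with one edge $T$ defines a trace $\Str T$, normalized to extend the supertrace of smoothing operators. We set $\Str=0$ on multiplication operators. Then $\Str$ vanishes on commutators, and $\Str[D,T]=d\Str T$.

\subsection{An exponential bound}
By Nash's theorem we may regard $M$ as a Nash (smooth semialgebraic) submanifold of a Euclidean space. Fix a finite list of locally defined Nash functions of one point, or of two distinct points, of $M$. Suppose a form is written as a sum of terms
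\begin{equation}\label{size}
c\;d\beta_1(f_1)\cdots d\beta_p(f_p),
\end{equation}
with $c$ bounded, $f_i$ in the list, and $\beta_i$ smooth of total variation at most $2$. We call $\sum\sup|c|$ its \emph{size}. The size of a letter includes that of $\eta^\Delta$. Every letter has such an expression, because $(x,x',|x-x'|,(x-x')/|x-x'|)$ embeds $M[2]$ in a Euclidean space.

\begin{lem}\label{bound}
Consider a graph with $v$ vertices of valence at most three and a letter on each edge. Its integral is at most $\Lambda^v$ times the product of the sizes of its decorations. The constant $\Lambda$ does not depend on the $\beta_i$.
\end{lem}

\begin{proof}
By the change of variables formula, $\int_{M^v}|d\beta_1(f_1)\cdots d\beta_{3v}(f_{3v})|$ is at most $2^{3v}$ times the largest number of nondegenerate solutions of a system $f_i=s_i$. These solutions are isolated points of a set defined by $O(v)$ polynomials of bounded degree in $O(v)$ variables. By the Milnor-Thom bound for semialgebraic sets \cite{BPR}, their number is at most exponential in $v$. So is the number of terms in the contraction of indices.
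\end{proof}

\subsection{A rational model}\label{ss:rational}
On a Nash manifold, let $\cS$ be the sheaf of commutative dg algebras over $\Q$ generated by symbols $[f]$ of degree zero, one for each local Nash function $f$. The only relations are $[f]=1$ where $f>0$ and $[f]=0$ where $f<0$.

The stalk of $\cS$ at $x$ is free on the $[f]$ and $d[f]$ with $f(x)=0$. So $\cS$ is a resolution of $\Q$. It is fine: if the sets $\{f_i>0\}$ cover, then the sections $[f_i]\prod_{j<i}(1-[f_j])$ form a partition of unity.

Let $\cB_\epsilon$ be the set of smooth distribution functions $\beta$ of random variables $s$, supported in a compact subset of $(0,\epsilon)$, for which $\log\log(1/s)$ has density at most $\epsilon$. This set is nonempty and convex.

The \emph{realization} of a section of $\cS$ is obtained by substituting $\beta\circ f$ for $[f]$. A finite collection of sections and identities over a compact set uses only finitely many relations. So, for small $\epsilon$, their realizations are smooth forms satisfying the same identities. Applying this to the \v Cech-de Rham complex shows that realization preserves cohomology classes.

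\begin{lem}\label{limit}
Let $f_1,\dots,f_k$ be Nash functions on an oriented Nash manifold of dimension $p\le k$. As $\epsilon\to0$, the integral
\[
\int d\beta(f_1)\cdots d\beta(f_p)\;\beta(f_{p+1})\cdots\beta(f_k)
\]
tends to a rational number, uniformly in $\beta\in\cB_\epsilon$.
\end{lem}

\begin{proof}
Let $n(s_1,\dots,s_k)$ be the signed number of nondegenerate solutions of $f_i=s_i$ ($i\le p$) at which $f_i>s_i$ ($i>p$). This is a bounded integer-valued function, determined by the signs of finitely many polynomials in $s$. The integral is the expectation of $n$ when the $s_i$ are independent with law $\beta$.

For a permutation $\pi$, consider the region
\[
s_{\pi(1)}<\delta,\qquad s_{\pi(j+1)}<s_{\pi(j)}^L\quad(1\le j<k).
\]
For large $L$ and small $\delta$, one monomial dominates each of our polynomials there. So $n$ is a constant $n_\pi$ on this region. The $k!$ regions are disjoint and equally likely, and their union has probability $1-O(\epsilon)$. The limit is therefore $\frac1{k!}\sum_\pi n_\pi$.
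\end{proof}

Choose a closed odd section $\omega\in\cS^2(S^2)$ of integral one. Represent the framing by a polynomial matrix $L(x)$ which maps $T_xM$ isomorphically to $\R^3$. Near the diagonal, let $\tilde\omega$ be the pullback of $\omega$ by the direction of $L(x)(x'-x)$.

We call a kernel \emph{rational} if it has the form $\gamma\tilde\omega+\gamma'$ with $\gamma,\gamma'\in\cS(M^2)$ and $\gamma$ supported near the diagonal. Cut $M^v$ into semialgebraic pieces and apply Lemma \ref{limit}. It follows that every graph integral made of rational kernels and sections of $\cS(M)$ has a rational limit.

\subsection{Retraction to simplicial cochains}
Suppose $d_A^2=0$, possibly modulo an ideal of functions on $Y$. Let $\sC$ be the twisted cochain complex of a sufficiently fine triangulation.

\begin{lem}\label{lattice}
There are chain maps $w\colon\sC\to\cE$ and $\rho\colon\cE\to\sC$, and a letter $K_0$ of residue $1$, such that
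\[
\rho w=1,\qquad[d_A,K_0]=1-w\rho .
\]
Their kernels are scalar forms times parallel transport inside small balls. For the angular form of \S\ref{ss:rational}, the scalar forms can be taken rational.
\end{lem}

\begin{proof}
Take a partition of unity $\lambda_i\in\cS^0(M)$ supported in the open stars of the vertices. Let $w$ be given by its Whitney forms.

For each simplex $\sx$ choose an open ball $U_\sx\supset\sx$ on which $\lambda_i=0$ for all $i\notin\sx$. We require that $U_\sx$ contain the balls of the faces of $\sx$. The compactly supported cohomology of a ball is $\Q$ in degree three. So we can choose, by induction on dimension, forms $\rho_\sx\in\cS_c^{3-\dim\sx}(U_\sx)$ with $d\rho_\sx=\pm\rho_{\partial\sx}$, and with integral one for vertices. Pairing with them defines $\rho$. The chain map $\rho w$ is diagonal, by the supports, and is the identity in degree zero. Hence $\rho w=1$.

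The kernel of $w\rho$ is closed and supported in a tubular neighborhood of the diagonal. It represents the Thom class, since $w\rho$ fixes constants. Let $\tilde\omega$ be a closed extension of $\omega$, and let $\chi$ be a cutoff equal to $1$ near the diagonal. Then $d(\chi\tilde\omega)$ also represents the Thom class, up to sign. Adding to $\chi\tilde\omega$ a compactly supported primitive of the difference gives $K_0$.

All these kernels have small range, so they can be twisted by parallel transport.
\end{proof}

\section{The partition function of a family of connections}\label{s:master}

\subsection{The master equation}
For use in Section \ref{s:sing}, we allow an auxiliary summand $\cA$ in $\cE$. It is a fiberwise acyclic complex of finite rank, with a perfect pairing of degree $-3$ and a compatible flat superconnection $D$. It is central for the bracket. It comes with a section $s$ of total degree one, and $Ds$ is added to $\bF$. Operators into or out of $\cA$ count as smoothing, and we add $\cA$ to $\sC$ as well. In all cases
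\[
D\bF=0,\qquad R:=D^2=\ad_\bF .
\]

Let $V\subset\cE$ be a graded subbundle of finite rank on which the pairing is perfect. Let $P$ be the orthogonal projector onto $V$, and put
\[
Q=1-P,\qquad D'=QDQ,\qquad R'=D'^2=Q(R-DPD)Q .
\]

\begin{defn}
A \emph{gauge} is such a subbundle $V$ together with an operator $K=QKQ\in\cW$ of degree $-1$. We require that $K$ be symmetric, $\la Ka,b\ra=(-1)^{|a|}\la a,Kb\ra$, and that
\begin{equation}\label{riccati}
E:=(Q-KD')(Q-D'K)=Q-[D',K]+KR'K=0 .
\end{equation}
\end{defn}

We do not require $K^2=0$. Put $\cL=V^2\oplus V^3$. Choose a local frame $\sigma^j$ of $\cL$ and the dual frame $e_j$ of $V^0\oplus V^1$. Let $\sa=\sum b_j\sigma^j$, with variables $b_j$ of degree $-1$ or $-2$ making $\sa$ of degree one. For a field $\alpha$ of degree one, put $\chi=\sa+\alpha$ and
\begin{equation}\label{action}
\cI=\la\bF,\chi\ra+\tfrac16\la\chi,[\chi,\chi]\ra+\la D\sa,\alpha\ra+\tfrac12\la D\sa,\sa\ra .
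\end{equation}
Let $\bE$ be the Wick functional with $\bE\,e^{\la J,\alpha\ra/h}=e^{-\la J,KJ\ra/2h}$, evaluated by graph integrals. Define
\[
\cZ=\bE\,e^{\cI/h}=\exp\sum_{\ell\ge0}h^{\ell-1}W_\ell ,
\]
where $W_\ell$ is the sum over connected $\ell$-loop graphs. For now it is a formal series in $\bF$ and $\sa$. It does not depend on the frame, because $\cL$ is isotropic and $K\cL=0$.

\begin{prop}\label{master}
Let $\Gamma$ be the connection matrix of $PDP$ in the frame $(\sigma,e)$, and put $\theta=-\frac12(\Str KR'+\Str\Gamma)$. Then $d\theta=0$ and
\begin{equation}\label{qme}
\Big(d+\frac1{2h}\la\bF,\bF\ra+\theta\Big)\cZ=\sum_j\frac{\partial\cZ_j}{\partial b_j},
\end{equation}
where $\cZ_j/\cZ$ is a sum over connected graphs with one extra leaf.
\end{prop}

\begin{proof}
Write $\hat J=h\,\delta/\delta\alpha$ and $O=e^{\cI/h}$. Let $\mathsf D$ apply $D$ to the coefficients of a functional of $\alpha$. Wick's rule and Lemma \ref{stokes} read
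\begin{gather}
\bE[\alpha\,O]=-\bE[K\hat J\,O],\label{wick}\\
d\,\bE[O]=\bE[\mathsf DO]-\tfrac1{2h}\bE\big[\la\hat J,[D,K]\hat J\ra O\big].\label{dE}
\end{gather}
Put $\Pi=(1-KD)(1-DK)$, so that $[D,K]=1+KRK-\Pi$.

The term $1$ does not act on short loops. It therefore contributes $\la J,J\ra O$, where $J=\bF+D\sa+\frac12[\chi,\chi]$ is the gradient of $\cI$. Expanding and using the Jacobi identity gives
\[
\mathsf D\cI-\tfrac12\la J,J\ra=-\tfrac12\la\bF,\bF\ra-\tfrac12\la R\alpha,\alpha\ra .
\]
By \eqref{wick},
\[
\bE[\la R\alpha,\alpha\ra O]=-h\Str(KR)\,\cZ-\bE[\la\hat J,KRK\hat J\ra O].
\]
So the terms with $KRK$ cancel in \eqref{dE}, and we obtain
\begin{equation}\label{pre}
\Big(d+\tfrac1{2h}\la\bF,\bF\ra-\tfrac12\Str KR\Big)\cZ=\tfrac1{2h}\bE\big[\la\hat J,\Pi\hat J\ra O\big].
\end{equation}

Insert $1=P+Q$ between the two factors of $\Pi$. By \eqref{riccati}, this gives $\Pi=(1-KD)P(1-DK)$. Writing $\hat x=(1-KD)x$, we get
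\[
\tfrac12\la\hat J,\Pi\hat J\ra=\sum_j\la\hat J,\hat\sigma^j\ra\la\hat J,\hat e_j\ra .
\]
A variation $\delta\sa\in\cL$ changes $\cI$ by $\la J,\delta\sa\ra+\la D\delta\sa,\alpha\ra$, since $\cL$ is isotropic. Using \eqref{wick} again,
\[
h\,\delta\,\bE[\la\hat J,\hat e_j\ra O]=\bE[\la\hat J,\widehat{\delta\sa}\ra\la\hat J,\hat e_j\ra O]+h\la D\delta\sa,\hat e_j\ra\cZ .
\]
So the right side of \eqref{pre} is a sum of $b$-derivatives, plus $\cZ$ times the supertrace of the matrix $\la D\sigma^j,\hat e_k\ra$. By duality this supertrace equals $\frac12(\Str\Gamma-\Str KDPD)$. This proves \eqref{qme}.

Finally, $d\Str KR'=\Str R'+\Str(KR')^2=\Str R'$, because $KR'$ is odd. Also $d\Str\Gamma=\Str(PDP)^2$. The off-diagonal blocks of $D$ cancel in the sum of these two traces. So the sum is $\Str R=0$, and $d\theta=0$.
\end{proof}

\subsection{Existence of gauges and convergence}\label{ss:exist}
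We work in one of two settings.

In the \emph{flat setting}, $d_A^2=0$ and $\cA=0$. Here $\m$ denotes the ideal of forms of positive degree on $Y$.

In the \emph{analytic setting}, $Y$ is real analytic, $I$ is an ideal of analytic functions with compact zero set $C$, and all data are analytic in $y$ near $C$. Here $\m$ is generated by $I$ and the forms of positive degree, and we assume $\bF\in\m$.

In both settings the data may depend smoothly on one more parameter $t\in[0,1]$. When $G$ acts, we choose everything invariant, by averaging, and use the Cartan model. Its variable $\varphi\in\g$ has degree two and is included in $\m$. Proposition \ref{master} holds equivariantly, as one sees by applying it to $Y\times_G\mathsf P$ for all principal bundles $\mathsf P$ with connection.

Call $V$ \emph{admissible} if, modulo $\m$, it is a subcomplex whose inclusion in $\cE$ is a fiberwise quasi-isomorphism. Then $R'\in\m$. Call $(V,K)$ an \emph{approximate gauge} if \eqref{riccati} is weakened to $E\in\m\cW$. For fixed $V$ this condition is convex in $K$.

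\begin{prop}\label{exist}
Let $V$ be admissible.
\begin{enumerate}
\item[(a)] Approximate gauges exist.
\item[(b)] The iteration $K\mapsto K+\frac12(KE+EK)$ turns an approximate gauge into a gauge, and leaves gauges unchanged. It terminates in the flat setting. In the analytic setting it gives a convergent series of words.
\item[(c)] The sums $W_\ell$ converge, and $|W_\ell|\le\Lambda^{\ell+1}\ell!$. In the flat setting this holds on compact sets. In the analytic setting it holds on a complex neighborhood of $C\times\{\varphi=b=0\}$ that does not depend on $\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Work modulo $\m$, and let $\iota\colon V\to\cE$ be the inclusion. The map $\rho\iota$ is a quasi-isomorphism of bounded complexes of projective modules. So there are a chain map $g$ and a homotopy $k$ with $1-\rho\iota g=[d_A,k]$. Since $Q\iota=0$, Lemma \ref{lattice} gives
\begin{equation}\label{start}
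Q=\big[d_A,\ Q(K_0+wk\rho-K_0\iota g\rho)Q\big].
\end{equation}
Lift the operator in parentheses to a letter of residue $1$. Then symmetrize it and multiply by $Q$ on both sides.

(b) The definition of $E$ implies $[D',E]=KR'E-ER'K$. Substitute this and $[D',K]=Q+KR'K-E$ into the new error. The result is a universal noncommutative polynomial in $K,R',E$. Each of its monomials contains $E$ and at least one further factor $E$ or $R'$. So the error gains a power of $\m$ at each step.

In the analytic setting, measure coefficients on a small complex neighborhood of $C$. Take $|\varphi|,|b|\le\delta$, and give each $dy$ and $dt$ the weight $\delta$. Give a sum of words the sum of the products of the sizes of its letters, with a large fixed weight per letter. Then $E$ and $R'$ have arbitrarily small norm, while $K$ stays bounded. So the iteration converges geometrically.

(c) Use the same norms in both settings. By Lemma \ref{bound}, the weight per letter absorbs the subdivision of edges. So $W_\ell$ is dominated by a count of connected $\ell$-loop graphs, weighted by $1/|\mathrm{Aut}|$. In this count edges and trivalent vertices have bounded weight, and vertices of valence one or two have small weight.

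The sums over attached trees and over chains of bivalent vertices converge. This settles $\ell\le1$. For $\ell\ge2$ it leaves an exponential factor times the weighted number of trivalent graphs, which is at most
\[
\frac{(6\ell-7)!!}{6^{2\ell-2}(2\ell-2)!}\le\Lambda^\ell\ell! . \qedhere
\]
\end{proof}

The same bounds hold for $\cZ_j/\cZ$. After division by $\cZ$, the identities of Proposition \ref{master} hold modulo every power of $\m$. Hence they hold for the convergent sums.

\subsection{The one-loop factor}
Where $d_A^2=0$ and $V$ is admissible, we have $\det H^\bullet\cong\det V$. So the frame $(\sigma,e)$ turns the Reidemeister torsion into a number $\tau$.

\begin{lem}\label{torsion}
Along a smooth path of flat connections with admissible $V$, we have $2\theta=d\log\tau$.
\end{lem}

\begin{proof}
For a path of acyclic complexes with differential $\partial$ and contraction $k$, put $\Theta=\Str(k\dot\partial)$. In finite dimensions this is the logarithmic derivative of the torsion.

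The same definition makes sense when $k$ is built from $\cW$. It does not depend on $k$, because $k-k'=[\partial,k'k]$ and $[\partial,\dot\partial]=0$. Choosing $k$ triangular shows that it is additive in extensions. For a homotopy equivalence, define $\Theta$ using its cone. As in the case of torsion, it follows that $\Theta$ is additive under composition.

The cone of $\iota\colon V\to\cE$ has contraction $\left(\begin{smallmatrix}K&0\\P&0\end{smallmatrix}\right)$. This gives
\[
\Theta(\iota)\,dt=\big(\Str K\dot d_A-\Str P\dot\iota\big)dt=2\theta .
\]
The same formula computes $\Theta(w)$, with $(1-w\rho)K_0(1-w\rho)$ in place of $K$. By the locality in Lemma \ref{lattice}, each term is a scalar times the trace of an element of $\ad\g_\C$. So $\Theta(w)=0$. Since $\rho w=1$, also $\Theta(\rho)=0$. Therefore $\Theta(\iota)=\Theta(\rho\iota)=\dot\tau/\tau$.
\end{proof}

\section{The volume class on the character variety}\label{s:smooth}

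In this section we prove Theorem \ref{A}.

\subsection{Definition and invariance}
Let a manifold $Y$ parametrize flat $G_\C$-connections with $H^0=0$ and $\dim H^1=n$. Extend them to a connection $\bA$ on $M\times Y$. Let $V$ be spanned by closed representatives of $H^1\oplus H^2$, and choose a gauge with framed $\omega$. Then $\la\bF,\bF\ra=0$ and all the $b_j$ are odd. Put
\[
\Omega=\pm h^n\int db\ \cZ .
\]
Since $\cZ$ has degree zero, $\Omega$ is an $n$-form with values in $\det\cL^*=\det H^1$. Since $W_0=\la\bF,\sa\ra+O(b^2)$, it is a power series in $h$. We fix the sign so that its constant term is the determinant of the natural map $TY\to H^1$. By Proposition \ref{master} and Lemma \ref{torsion}, $\Omega$ is closed for the flat connection defined by $\tau$.

The choices of $\bA$, of the representatives, and of the form on $S^2$ range over affine spaces. By Proposition \ref{exist}, any two choices of gauge are therefore joined by a chain of gauges over $Y\times[0,1]$. Lemma \ref{stokes}(b) gives no extra term. Hence $[\Omega]$ is independent of all choices, and it is natural in $Y$.

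There is a smooth affine $\Q$-variety $Y$ with a map to $X$ that induces an isomorphism on $H^n(\,\cdot\,,\bL)$. To get one, take an algebraic approximation to the Borel construction \cite{EG}, followed by Jouanolou's affine bundle. We define $\z=[\Omega]$ on $Y(\C)$.

The group $H^n(Y,\bL)$ is detected by finitely many compact cycles. Gevrey-1 series are closed under products and exponentials. So Proposition \ref{exist}(c) gives Theorem \ref{A}(c).

\subsection{Comparison with $Z^{\mathrm{glob}}$}
Fix a metric on $M$. Let $Y=\cM'$, working in orbifold charts where needed. Take the universal connection $\bA$ whose mixed curvature $\zeta\in\Omega^1(Y,\Omega^1(M,\g))$ is harmonic. Let $V$ be the harmonic forms.

The Hodge propagator $K_A=d_A^*G_A$ is a letter for the angular form of the Levi-Civita connection \cite[PL5]{AS1}, \cite{AS2}. Put
\[
K=K_A\big(Q+[D'-d_A,K_A]\big)^{-1},
\]
which is a finite sum of words. In the image of $Q$, both the image and the kernel of $K$ consist of the coexact forms, and $KD'=1$ on coexact forms. Thus $Q-D'K$ takes values in coexact forms, and $Q-KD'$ kills them. So $K$ is a gauge.

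It follows that $\cZ$ is the Feynman expansion, over coexact $\alpha$, of the action
\[
S_{CS}(A+\chi)-S_{CS}(A)+\la\zeta,\sa\ra+\tfrac12\la\chi,\nabla\chi\ra,\qquad\nabla=D-d_A .
\]
Differentiating $d_A^*\chi=0$ shows that the exact part of $\nabla\chi$ is $d_AG_A\ad^*_\zeta\chi$. Only this part pairs with $\alpha$. So the last term of the action equals
\[
\tfrac12\la\alpha,d_AG_A\ad^*_\zeta\alpha\ra+\la\alpha,d_AG_A\ad^*_\zeta\sa\ra .
\]
This is the action in the integral formula for $Z^{\mathrm{glob}}$ in \cite[\S5.4]{MW1}. The Berezin integral over $\zeta$ in that formula extracts the top form on $Y$. Hence $|\tau|^{1/2}\Omega$ is $Z^{\mathrm{glob}}$ without its phases.

Now deform the Levi-Civita connection, through metric connections, to the trivial connection of an orthonormal framing. By Lemma \ref{stokes}(b), this multiplies $[\Omega]$ by the exponential of the integrated anomaly. The anomaly is a universal multiple of the Pontryagin form \cite[\S6]{AS2}. Its integral is the higher-loop gravitational counterterm in $Z^{\mathrm{glob,ren}}$. This proves Theorem \ref{A}(a).

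\subsection{Rationality}
Let $Y$ be the affine variety above. The family consists of a torsor on $Y$ with an action of $\pi_1M$. As $Y$ is affine, the torsor has an algebraic connection. Pull it back to the star of each vertex of $M$, and glue with the $\lambda_i$ to get $\bA$.

Choose an algebraic splitting of $\sC$ onto its cohomology, and let $V$ be the image of the cohomology under $w$. The pairing on $V$ is the cup product, so it is algebraic over $\Q$.

Now $P$, the operator in \eqref{start}, and the gauge produced from it are sums of words in rational kernels. Their coefficients are algebraic forms on $Y$, defined over $\Q$. Realize them with $\beta\in\cB_\epsilon$.

The coefficient of $h^k$ in $\Omega$ is then a linear combination of finitely many fixed algebraic forms. By Lemma \ref{limit}, the coefficients of this combination have rational limits. For every $\beta$ the combination is closed and represents $\z_k$. These are closed conditions in a finite-dimensional space, so they hold in the limit. This proves Theorem \ref{A}(b). \qed

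\section{Singular and reducible components}\label{s:sing}

In this section we prove Theorem \ref{B}. We realize $G$ as a group of orthogonal matrices defined over the real algebraic numbers.

\subsection{Charts}
An \emph{ambient space} for $C$ is an analytic Riemannian $G$-manifold $Y$, with an invariant section $r$ of an equivariant bundle $\bT^2$, whose zero locus is identified with $C$ as an analytic space. A presentation of $\pi_1M$ gives one with $Y\subset G^m$, where $r$ consists of the relators in a local coordinate on $G$. We shrink $Y$ around $C$ whenever convenient.

We use the equivariant analytic setting, with $I=(r)$. Modulo $I$ there is a complex
\[
\bT=\big[\g\xrightarrow{\ a\ }TY\xrightarrow{\ dr\ }\bT^2\big]
\]
in degrees $0,1,2$, where $a$ is the infinitesimal action. We choose signs so that $\mathsf t=(\varphi,dy,r)$ is a cocycle in $(\m/\m^2)\otimes\bT$.

For a Euclidean bundle $N$, let $\cA(N)=[N\xrightarrow{\,i\,}N^*]$, in degrees $1,2$, with $i=\sqrt{-1}$. Let $\cA'$ be the sum of $[\g\xrightarrow{\,1\,}\g]$, in degrees $0,1$, and its dual, in degrees $2,3$. Each of these complexes has an evident contraction $k$ and a metric connection $\nabla$. If $\partial$ is the differential and $R_\nabla$ the equivariant curvature, then $D=\partial+\nabla-kR_\nabla$ is flat and compatible with the pairing. We take
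\[
\cA=\cA(TY)\oplus\cA'.
\]

\begin{defn}
A \emph{chart} consists of the following invariant analytic data.
\begin{enumerate}
\item[(i)] A real connection $\bA$ on $M\times Y$, identified modulo $\m$ with the tautological flat family.
\item[(ii)] A real section $s=(s^0,s^1)$ of $\cA$. Here $s^0$ is a 1-form with values in $\cA^0=\g$, and $s^1$ is a vector field with coefficients in $I$.
\item[(iii)] A smoothing map $\kappa\colon\cE\to\bT$, real in degrees $\le1$, which is a chain map modulo $I$. It is the identity on $\cA^0\oplus TY$ and zero on the dual half of $\cA'$.
\end{enumerate}
These must satisfy
\begin{equation}\label{chart}
\kappa(\bF)\equiv\mathsf t\pmod{\m^2}.
\end{equation}
\end{defn}

\begin{lem}\label{standard}
The presentation of $\pi_1M$ given by a fine triangulation and a maximal tree admits a chart with $s=0$.
\end{lem}

\begin{proof}
A point of $Y$ assigns elements $g_{ij}\in G$ to the edges, with $g_{ij}=1$ on the tree. Write $g_{ik}g_{kj}=(1+r_{ikj})g_{ij}$, so that $r_{ikj}\in I$.

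On each simplex, with barycentric coordinates $\lambda$, replace $g_{ij}$ by the point of $G$ nearest to $\sum_k\lambda_kg_{ik}g_{kj}$. This is the averaging procedure of \cite{GKR}. The defect $r$ is a cocycle to first order, so the new defect is quadratic in the old one. Iterating gives a true cocycle $\tilde g_{ij}(\lambda,y)$, compatible with faces and analytic near $C$. Modulo any power of $I$ it is polynomial in $\lambda$ and $y$, with algebraic coefficients. Modulo $I^2$ it equals $(1+\sum_k\lambda_kr_{ikj})g_{ij}$.

Substitute the partition of unity of Lemma \ref{lattice} for $\lambda$. On the star of $i$, put $\bA=\sum_j\lambda_j\tilde g_{ij}\,d\tilde g_{ij}^{-1}$. Modulo $\m^2$ and up to sign, the component of $\bF$ of degree $\dim\sx$ on $U_\sx$ is
\[
\varphi,\qquad d\lambda_j\,dg_{ij}g_{ij}^{-1},\qquad 2r_{ijk}\,d\lambda_jd\lambda_k
\]
for a vertex, an edge and a triangle respectively.

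Identify $\bT$ with the cochains in $\sC^{\le2}$ that are constant in degree $0$ and vanish on the tree in degree $1$. We have shown that $\rho\bF\equiv\mathsf t$. On forms, let $\kappa$ be $\rho$ followed by the retraction onto $\bT$ along the tree.
\end{proof}

Given a chart, let $\cL\cong(\g\oplus TY)^*$ be the image of the transpose $\kappa^*$ of the part of $\kappa$ in degrees $\le1$. It is a subcomplex modulo $I$.

\begin{lem}\label{acyclic}
At every point of $C$, the complex $\cL^\perp/\cL$ is acyclic.
\end{lem}

\begin{proof}
We have $H^0=\ker a$ and $H^1=\ker dr/a\g$, and the components of $\bF$ represent these identifications. So \eqref{chart} has two consequences. First, $\kappa$ maps $H^0$ isomorphically to $\ker a$. Second, a closed 1-form $\alpha$ with $\kappa\alpha\in a\g$ is exact. The first shows that $\cL^\perp/\cL$ has no cohomology in degree zero.

A cocycle of degree one is a triple $x=(\alpha,v,u)\in\Omega^1(M,\g)\oplus TY\oplus\g$, with complex coefficients, such that
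\[
\kappa x=\kappa\alpha+v+au=0,\qquad d_Ax=\kappa^*p
\]
for some $p\in T^*Y$. In particular $iv=p$. Since $\kappa$ is real, $\la d_Ax,\bar x\ra=p(\kappa\bar x)=0$. The imaginary part of the left side is $|v|^2$. So $v=p=0$.

It follows that $\alpha=d_Ac$ for some $c$, and $x=d_A(c,u)$ with $\kappa c+u\in\ker a$. Changing $c$ by an element of $H^0$ puts $(c,u)$ in $\cL^\perp$. So there is no cohomology in degree one. Duality gives degrees two and three.
\end{proof}

By Lemma \ref{lattice}, $\cL^\perp/\cL$ is a perfect complex modulo $I$, so it is acyclic modulo $I$. Hence $\cE/\cL\to\bT^{\le1}$ has a chain section $e$, and such sections form an affine space. Lift $e$ to $Y$ and put $V=\operatorname{im}e\oplus\cL$. This subbundle is admissible. Choose a gauge with framed $\omega$.

\subsection{Definition of $Z_C$}
The closed 1-form $\frac12\la\bF,\bF\ra$ has coefficients in $I$, and a neighborhood of $C$ retracts to $C$. So this form has a unique primitive $S$ vanishing on $C$. Put $f=S+W_0|_{b=0}$.

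\begin{lem}\label{decay}
$\Im f\ge c|r|^2$ near $C$, for some $c>0$.
\end{lem}

\begin{proof}
Let $F$ be the part of $\bF$ of degree zero on $Y$, and let $x=(\alpha,v,u)=-KF$. Then $\kappa x=0$, and
\[
f=S+\tfrac12\la F,x\ra+O(|r|^3),\qquad\Im S=\tfrac12|s^1|^2 .
\]
Since $d_AF=0$, we have
\begin{equation}\label{crit}
F+d_Ax\equiv PF=\kappa^*p\pmod{I^2}
\end{equation}
for some covector $p$. The $T^*Y$-component of this equation is $i(s^1+v)\equiv p$.

Pair \eqref{crit} with $\bar x$ and take imaginary parts. This gives $\Im\la F,x\ra=2s^1\cdot\Re v+|v|^2+O(|r|^3)$. Hence
\[
\Im f=\tfrac12|s^1+v|^2+O(|r|^3)=\tfrac12|p|^2+O(|r|^3).
\]
Finally, apply $\kappa$ to \eqref{crit}. By \eqref{chart} we get $r\equiv\kappa\kappa^*p$ modulo $I^2$. So $|r|=O(|p|)$.
\end{proof}

The form $\theta$ is a flat connection on the line of densities on $Y$ divided by densities on $\g$.

\begin{lem}\label{nu}
Near $C$ there is a canonical section $\nu$ of this line with $d\nu=\theta\nu$. On $C$ it equals $u_C\tau^{1/2}$ up to an eighth root of unity.
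\end{lem}

\begin{proof}
Replace the differential $i$ of $\cA(TY)$ by $i\varepsilon$, with $0<\varepsilon\le1$. Lemma \ref{acyclic} still holds, so the torsion $\tau_\varepsilon$ is defined. In real frames on $C$, put
\[
\nu=|\tau_1|^{1/2}\exp i\Big(\varpi+\frac12\int_0^1\partial_\varepsilon\arg\tau_\varepsilon\,d\varepsilon\Big).
\]
We must check that $\nu$ is continuous where $\sign A$ jumps.

The differential of $\cL^\perp/\cL$ defines the quadratic form
\[
\la\alpha,d_A\alpha\ra+i\varepsilon(\kappa\alpha+au)^2
\]
on elements of degree one modulo exact ones. Near a given point of $C$ and for small $\varepsilon$, eliminate the coexact modes above a spectral cutoff. This leaves a nondegenerate form $q_\varepsilon$ with $\Im q_\varepsilon\ge0$ on a finite-dimensional real space. By multiplicativity of torsion,
\[
\arg\tau_\varepsilon=-\arg\det(-iq_\varepsilon)+O(\varepsilon)\pmod{\pi/2},
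\]
with a continuous error term.

The standard branch of $-\frac12\arg\det(-iq_\varepsilon)$ is continuous for $\varepsilon>0$. At each point it tends to $\frac\pi4\sign q_0$ as $\varepsilon\to0$. The difference $\sign A-\sign q_0$ is the eta invariant of the modes above the cutoff, which is locally constant on flat connections \cite{APS}. Hence $\nu$ is continuous and $\nu^2/\tau$ is locally constant.

By Lemma \ref{torsion}, $\nu$ is parallel along arcs in $C$. It therefore extends to a parallel section near $C$.
\end{proof}

By \eqref{chart}, at points of $C$ the quadratic part of $W_0$ in the variables $(\varphi,dy,b)$ is the perfect pairing of $(\varphi,dy)$ with $b$. For degree reasons there are no linear terms, at any point of $Y$. So we may integrate out $(\varphi,dy,b)$, by Berezin integration in the odd variables and formal stationary phase in the even ones. We normalize this operation to give $1$ on the exponential of that pairing divided by $h$.

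The operation turns $e^{S/h}\cZ$ into $e^{f/h}\sum_ka_kh^k$. Stationary phase preserves analytic symbols \cite[\S2]{Sj}. So Proposition \ref{exist} gives $|a_k|\le\Lambda^{k+1}k!$ on a fixed complex neighborhood of $C$.

\begin{defn}
$Z_C$ is the asymptotic expansion, as $\hbar\to0^+$, of
\begin{equation}\label{ZC}
\frac{(2\pi\hbar)^{(\dim G-\dim Y)/2}}{\vol G}\ \sum_{k\ge0}h^k\int_Ye^{if/\hbar}a_k\,\nu ,
\end{equation}
where the integral is over a small compact neighborhood of $C$.
\end{defn}

The dependence on a density on $\g$ cancels between $\nu$ and $\vol G$. By Lemma \ref{decay} the neighborhood does not matter, and by Lemma \ref{laplace} the expansion exists.

\subsection{Independence of choices}

\begin{prop}\label{indep}
$Z_C$ is the same for all presentations, charts and gauges.
\end{prop}

\begin{proof}
\emph{Step 1: paths of charts.} A path of charts, metrics and framed angular forms carries a gauge over $Y\times[0,1]$. Two gauges for one chart are joined by interpolation and Proposition \ref{exist}(b).

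Multiply \eqref{qme} by $e^{S/h}\nu$, and take the component of degree one in $t$ and top degree on $Y$. The contraction term of the Cartan differential lowers the degree on $Y$, so it does not contribute. Integration over $\varphi$ and $b$ kills the right side. So the $t$-derivative of the integrand of \eqref{ZC} is the differential of $e^{f/h}$ times a Laurent series in $h$. By Lemma \ref{decay}, the boundary terms are exponentially small. Hence $Z_C$ is constant along the path.

\emph{Step 2: two charts on the same $Y$.} The choice of generators $r$ of $I$ is immaterial, since it affects only the degree-two part of $\kappa$.

The two bundles are identified modulo $I$. Lift this identification with a partition of unity on $M$, average it over $G$, and project it to the group. Then $\gamma=\bA_1-\bA_0$ lies in $\m$. Regard $\kappa_0\gamma$ as a section of $\cA^0\oplus TY$. The data
\[
(\bA_0+t\gamma,\ s_0-t\kappa_0\gamma,\ \kappa_0)
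\]
satisfy \eqref{chart}, because $\kappa_0$ is a chain map and kills $\gamma-\kappa_0\gamma$. Once the connections agree, \eqref{chart} is an affine condition on $(s,\kappa)$. So any two charts are joined by a path.

\emph{Step 3: enlarging $Y$.} Let $Y\subset Y'$ be ambient spaces. Identify $Y'$ with a neighborhood of the zero section of the normal bundle $N$, with fiber coordinate $z$. Pull back a chart from $Y$, and add the summand $\cA(N)$ with section $z$. This is a chart on $Y'$.

Take $V\oplus\cA(N)$ and the same $K$. The differentials $dz$ enter only through the pairing of $\nabla z$ with the new variables $b$. So the $a_k$ are unchanged, $f$ becomes $f+\frac i2|z|^2$, and $\nu$ is multiplied by the Euclidean density of $N$. The Gaussian integral over $z$ cancels the change of the prefactor in \eqref{ZC}.

Finally, the ambient spaces of two presentations embed, as graphs of word maps, in the ambient space for the union of their generators.
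\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(a), (b)]
By Step 3 we may multiply $Y$ by a line and assume that $\dim Y-\dim G$ is even. Part (b) then follows from Lemma \ref{laplace}(a), with $F=-if$.

Let $C$ be smooth and irreducible. By Steps 2 and 3 we may take $Y=C$. Pull back from $C/G$ a connection $\bA$ and representatives $V_0$, as in Section \ref{s:smooth}. Let $s^1=0$, and let $s^0$ be, up to sign, a connection form for $C\to C/G$. Let $\kappa$ project 1-forms to $V_0^1\cong H^1$, viewed as the horizontal subspace of $TC$. This is a chart.

Now scale $\kappa$ on the auxiliary summand $TY$ down to zero. Equation \eqref{chart} and the acyclicity of $\cL^\perp/\cL$ persist, so Step 1 applies. At the end of this path $\cA(TY)$ decouples and $V=V_0\oplus\cA'$.

The summand $\cA'$ absorbs the integration over $\varphi$ and over the vertical part of $dy$, and contributes $1$. The torsion $\tau_\varepsilon$ is independent of $\varepsilon$. So $\nu$ is $e^{i\varpi}|\tau|^{1/2}$ times the Haar density of the orbits. A generic orbit has volume $\vol G/z$. The formula in (a) now follows from Theorem \ref{A}(a).
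\end{proof}

\subsection{Periods}

\begin{proof}[Proof of Theorem \ref{B}(c)]
\emph{Step 1: rational data.} Use the chart of Lemma \ref{standard}. Let $\cO$ be the ring of regular functions on $G^m$ over $\overline\Q$, with the invariant functions that do not vanish on $C$ inverted. A complex that is perfect over $\cO/I$, equivariant, and acyclic at the points of $C$ is acyclic.

The algebra $\cS(M)$, with the limiting integral of Lemma \ref{limit}, satisfies Stokes' theorem, and its twisted cohomology satisfies Poincar\'e duality. These are the only properties of forms used in Lemma \ref{acyclic}. So we may choose $e$ in $\cS$, with coefficients in $\cO$, using the limiting pairing.

Realize these data with $\beta\in\cB_\epsilon$. For small $\epsilon$ the pairing on $V$ is close to its limit, so it is perfect and $V$ is admissible. To get $g$ and $k$ in \eqref{start}, choose a contraction $c$ of the limiting cone of $\rho\iota$. If $\partial$ is the differential of the realized cone, then $c[\partial,c]^{-1}$ contracts that cone.

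The approximate gauge is now built from rational kernels, the cocycle $\tilde g$, and finitely many matrices. The entries of these matrices are rational functions of $y$ and of finitely many graph integrals, regular at the limit.

\emph{Step 2: passage to the limit.} The sizes \eqref{size} are bounded independently of $\beta$. So Proposition \ref{exist} and Lemma \ref{decay} hold uniformly in $\beta$. They also hold uniformly over $Y\times[0,1]$ for the realization by $(1-t)\beta_0+t\beta$, because $\beta-\beta_0$ has variation at most $2$.

By Step 1 of Proposition \ref{indep}, long enough truncations of \eqref{ZC} for $\beta$ and for $\beta_0$ differ by $O(\hbar^n)$. Here $n$ is any given integer, and the estimate is uniform in $\beta$.

Keep $\beta_0$ fixed and let $\beta\in\cB_\epsilon$ with $\epsilon\to0$. The functions $f$, $a_k$ and $\nu$ are bounded on a complex neighborhood of $C$. Their Taylor coefficients along $C$ converge, by Lemma \ref{limit}. So the functions converge, and their limits also compute $Z_C$. From now on we use these limits.

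\emph{Step 3: algebraicity.} By Lemma \ref{limit}, each of $W_0|_{b=0}$, $a_k$, $dS$ and $\theta$ has coefficients in $\cO$ modulo any power of $I$. The denominators come from a fixed finite set. So we may work on one affine open subset of $G^m_\C$, and we may assume that every irreducible component of $\{r=0\}$ in it meets $C$. Lift $\tau$ to a unit $\tilde\tau\in\cO$.

The forms $dS$ and $2\theta-d\log\tilde\tau$ are closed elements of the $I$-adically completed algebraic de Rham complex. They vanish along arcs in the complex zero set of $r$ near $C$; for the second form this is Lemma \ref{torsion}. By analytic continuation they vanish along all arcs in that set.

After extension of scalars to $\C$, the completed complex computes the singular cohomology of the zero set \cite[IV.1.1]{Ha}. So both forms have primitives over $\overline\Q$ in the completed ring. Compare Taylor series at the points of $C$. We find that $S$ and $\nu/(u_C\tilde\tau^{1/2})$ agree, modulo any power of $I$, with elements of $\cO$.

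\emph{Step 4.} Replace $f$, $a_k$ and $\nu/u_C$ by these algebraic approximations modulo $I^n$. By Lemma \ref{decay}, this changes each integral in \eqref{ZC} by $O(\hbar^{n/2-1})$. So any given coefficient $B_{\mu j}$ is computed by algebraic data, and Lemma \ref{laplace}(b) applies. Finally, $\vol G$ is an algebraic multiple of a power of $\pi$.
\end{proof}

\appendix
\section{Laplace integrals with complex phase}

We use two published results.

First, consider the algebra generated by globally subanalytic functions and the logarithms of positive ones. It is stable under integration with parameters \cite[Theorem 1.3]{ClM}. In one variable, its elements have convergent expansions near $0^+$ in rational powers, with a common denominator, and boundedly many powers of the logarithm.

Second, for a regular function $F$ on a smooth affine variety over $\overline\Q$, there is an identity $\mathsf b(s)F^s=\mathsf P(s)F^{s+1}$. Here $\mathsf b\neq0$ is a polynomial and $\mathsf P(s)$ is an algebraic differential operator, polynomial in $s$. Both are defined over $\overline\Q$ \cite{Be}.

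\begin{lem}\label{laplace}
Let $C$ be a compact connected subset of a real analytic manifold, and let $Y$ be a small compact semianalytic neighborhood of $C$. Let $F$ be analytic, with $F=0$ on $C$ and $\Re F>0$ off $C$. Let $\gamma_k$ be analytic densities with $|\gamma_k|\le\Lambda^{k+1}k!$ on a complex neighborhood of $C$.
\begin{enumerate}
\item[(a)] The series $\sum_k\hbar^{k+1}\int_Ye^{-F/\hbar}\gamma_k$ has an asymptotic expansion. This expansion is the termwise Laplace transform of a convergent series of the form \eqref{nilsson}.
\item[(b)] Suppose the manifold is the real locus of a smooth affine variety, $F$ is regular, and the $\gamma_k$ are semialgebraic, all defined by algebraic numbers. Then the coefficients of that series are periods.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $\hat\gamma(s)=\sum_k\gamma_ks^k/k!$, and shrink $Y$ so that $|F|$ is small. For small $\xi$ outside $F(Y)+\R_{\ge0}$, define
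\[
\Phi(\xi)=\int_Y\log(F-\xi)\,\hat\gamma(\xi-F).
\]
The argument of $F-\xi$ is a subanalytic function. So, by the first result above, $\Phi$ is a convergent series in $(-\xi)^{1/q}$ and $\log(-\xi)$ on an interval $-2\delta<\xi<0$. The exponents are nonnegative, since $\Phi=O(|\log|\xi||)$ there.

Choose $0<\delta'<\delta/2$ so that $\Re F\le\delta'$ implies $|F|<\delta/2$. The arc $\{|\xi|=\delta,\ \Re\xi\le\delta'\}$ then avoids the cuts, and the series represents $\Phi$ on it. We integrate $e^{-\xi/\hbar}\Phi(\xi)/2\pi i$ over this arc in two ways.

By Watson's lemma for Hankel contours, the integral is asymptotic to the termwise Laplace transform of $B$. Here $2\pi iB$ is the jump of the series across $\R_{>0}$, so $B$ converges.

Alternatively, fix a point of $Y$ and push the arc to the line $\Re\xi=\delta'$. Up to $O(e^{-\delta'/\hbar})$, we are left with the integral of $e^{-\xi/\hbar}\hat\gamma(\xi-F)$ along the cut from $F$ to that line. This equals $\sum_{k<n}\hbar^{k+1}e^{-F/\hbar}\gamma_k+O(\hbar^{n+1})$, uniformly on $Y$. Integrating over $Y$ proves (a).

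(b) It suffices to treat one density $\gamma$. The case $F\equiv0$ is clear, so assume $C$ has measure zero. Let $\chi$ be a semialgebraic cutoff of high finite smoothness, equal to $1$ near $C$. For small $\Re s>0$,
\[
\int_0^\infty\hbar^{-s-1}\int e^{-F/\hbar}\chi\gamma\ d\hbar=\Gamma(s)\zeta(s),\qquad\zeta(s)=\int F^{-s}\chi\gamma .
\]
Consequently the polar part of $\zeta(s)/s$ at $\mu>0$ is
\[
\sum_jB_{\mu j}\,\frac{(-1)^jj!}{(\mu-s)^{j+1}},
\]
and $B_{0j}=0$.

Apply Bernstein's identity repeatedly and integrate by parts. This expresses the Laurent coefficients of $\zeta$ at $\mu$ as $\overline\Q$-linear combinations of integrals $\int F^{\mu'}\log^jF\cdot\gamma'$. In them $\mu'>0$ is rational and $\gamma'$ is a bounded semialgebraic density. Substituting $\log F=\int_0^1(F-1)\,dt/(1+t(F-1))$ writes them as absolutely convergent integrals of semialgebraic functions. So they are periods.
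\end{proof}

\end{document}
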